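\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\def\ZZ{\mathbb Z}
\def\CC{\mathbb C}
\def\RR{\mathbb R}
\def\WW{\mathcal W}
\def\VV{\mathcal V}
\def\gl{\mathfrak{gl}}
\def\vac{\vert0\rangle}
\def\ket#1{\vert #1\rangle}
\def\ad{\mathrm{ad}}
\def\bea{\begin{eqnarray}} \def\eea{\end{eqnarray}}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Unitary Members of the Two-Parameter Family \\
of $\WW_\infty$ Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The points of the two-parameter family of $\WW_\infty$ vertex algebras
at which the simple quotient is unitary are completely determined. They
are the $\WW_N$ algebras with $c\geq N-1$ or in the discrete series, the
linear $\WW_\infty$ algebra at positive even central charge, the
$\mathrm{SL}(2,\RR)/\mathrm U(1)$ parafermions, and one further series
labeled by two integers. In particular, the Friedan--Qiu--Shenker
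alternative for the central charge holds for every $\WW_N$. The necessary
conditions come from vectors whose norms factorize as functions of the
number $N$ of free fields, a method known from the theory of bilocal
fields. The additional series is constructed from a product of three
factors, with a conjugation that reverses their order.
\end{abstract}

\vskip5mm

MSC 2020: 17B69, 17B68, 81R10, 81T40

\section{Introduction}
\label{sec1}

Many chiral algebras of two-dimensional conformal field theory are
generated by the stress-energy tensor $L$ and one primary field $W$ of
weight three. They are organized into a single family in the following way.

Normalize $W$ so that
\bea \label{WW}
W(z)W(w)\sim\frac{c/3}{(z-w)^6}+\frac{2L(w)}{(z-w)^4}
+\frac{\partial L(w)}{(z-w)^3}+\frac{W^4(w)}{(z-w)^2}+\cdots,
\eea
and define $W^{s+1}=W_{(1)}W^s$ for $s\geq4$. Suppose that
$L,W,W^4,W^5,\ldots$ generate the algebra freely, and that $W\mapsto-W$ is
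an automorphism. Then the Jacobi identity leaves just one parameter
$\lambda$ besides the central charge. It is defined by
\bea \label{lambda}
W_{(3)}W^4=\big(31-16(c+2)\lambda\big)\,W .
\eea
The resulting vertex algebra $\WW(c,\lambda)$ was anticipated in the
physics literature (see \cite{GG12}). Its existence and uniqueness were
proved by Linshaw \cite{L21}. Its structure constants are real polynomials
in $c$ and $\lambda$. For $\lambda\neq0$ we shall use the coordinates
$N,q$ given by
\bea \label{Nq}
c=(N-1)\big(1+N(N+1)q\big),\qquad
\frac1\lambda=(N-2)\big(4+N(N+2)q\big).
\eea
When $N\geq3$ is an integer, $\WW(c,\lambda)$ has the principal
$W$-algebra $\WW_N$ as a quotient. For general $N$ it is the algebra
$\WW_\infty[N]$ of higher spin gravity in three dimensions.

Our aim is to find all $(c,\lambda)$ for which the simple quotient of
$\WW(c,\lambda)$ is {\em unitary}, and can therefore occur in a unitary
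conformal field theory.

For the Virasoro algebra the corresponding problem was solved by Friedan,
Qiu and Shenker \cite{FQS86} and by Goddard, Kent and Olive \cite{GKO86}.
For $\WW(c,\lambda)$, the results known to us concern particular curves or
asymptotic regimes. The algebra $\WW_3$ was studied for $c<2$ in
\cite{M89}, and shown to be unitary for $c\geq2$ by Carpi, Tanimoto and
Weiner \cite{CTW23}. The discrete series of $\WW_N$ is unitary by the coset
theorem of Arakawa, Creutzig and Linshaw \cite{ACL19}, and constraints on
$\WW_N$ modules with $c>N-1$ were found in \cite{ACHMP18}. On the curves
$q=0$ and $\lambda=0$ the problem reduces to one for Lie algebras, treated
in \cite{KR93,FKRW95} and \cite{KL00}, respectively. The noncompact
parafermions \cite{DPL89,BK92} give a unitary curve along which $N$ varies.
Obstructions for $N>2$ at large $c$ were pointed out in \cite{Pe16}. A
complete answer is available for a different class of algebras, the minimal
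$W$-algebras \cite{KMP23}.

Our starting point is an argument used by Bakalov, Nikolov, Rehren and
Todorov \cite{BNRT07}, following \cite{NST02}, for bilocal fields in four
or more dimensions. The commutators of these fields contain a real
parameter $N$, and they are realized by $N$ free fields when $N$ is a
positive integer. The norm square of a suitable determinant vector is a
polynomial in $N$. The free field realizations identify it as a positive
multiple of
\bea \label{falling}
N(N-1)\cdots(N-n+1).
\eea
Positivity then makes $N$ an integer, and the cases that survive are
unitary because they occur in a Fock space.

This argument applies directly on the two linear curves. To carry it over
to the nonlinear algebras, we combine it with the action of the affine
Yangian of $\gl_1$ on plane partitions \cite{FJMM12,SV13,MO19,T17,Pr16}.
The determinant is replaced by a vector attached to a rectangular Young
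diagram, and (\ref{falling}) by a product over its boxes. Rectangles in
different coordinate planes quantize different parameters.

The sign of $\lambda$ divides the problem into two parts, because the
Yangian involves an auxiliary current whose norm has to be given the sign
of $\lambda$. For $\lambda>0$ we find that $N$ must be an integer
(Sect.~\ref{sec2}). For $\lambda<0$ one has $1<N<2$. There we follow the
signature of an indefinite form across the zeros of the box products, in
the spirit of \cite{FQS86}. What remains is the parafermion curve and a
doubly infinite discrete series (Sect.~\ref{sec3}). Some low weight
computations that fix our normalizations are collected in
Appendix~\ref{AA}.

\section{Classification: the case $\lambda\geq0$}
\label{sec2}

We first treat nonnegative $\lambda$. The three lemmas of this section do
not depend on the sign of $\lambda$ and will be used again in the next one.

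\subsection{Statement of the results}

A vertex operator algebra is {\em unitary} \cite{DL14,CKLW18} if it has a
scalar product and an antilinear involutive automorphism $\theta$, fixing
the conformal vector, such that
\bea \label{adjoint}
(b_m)^*=(-1)^n(\theta b)_{-m}
\eea
for every quasiprimary $b$ of weight $n$. We call the point $(c,\lambda)$
unitary if the simple quotient of $\WW(c,\lambda)$ is unitary and different
from $\CC$.

At such a point $c>0$. Since $W$ spans the primary vectors of weight three,
(\ref{WW}) and (\ref{adjoint}) give $\theta W=-W$, and then (\ref{lambda})
shows that $\lambda$ is real. From now on we assume $c>0$ and
$\lambda\in\RR$. The algebra $\WW(c,\lambda)$ carries a symmetric bilinear
form in which the vacuum has norm one and $L_m,W_m$ are the transposes of
$L_{-m},W_{-m}$. Its radical is the maximal ideal. Thus $(c,\lambda)$ is
unitary if and only if this form is nonnegative on {\em real} vectors,
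i.e., on real combinations of words in the modes applied to $\vac$.

Eliminating $q$ from (\ref{Nq}) gives
\[
\frac1\lambda=(N-2)\Big(4+\frac{(N+2)(c-N+1)}{N^2-1}\Big).
\]
For fixed $c>0$, the right-hand side goes from $-\infty$ to $0$ on
$1<N<2$, and from $0$ to $+\infty$ on $N>2$. We may therefore take $N$ and
$q$ real, with $N>2$ if $\lambda>0$, and $1<N<2$ if $\lambda<0$.

\medskip

\noindent
{\bf Theorem 1.} {\it A point with\/ $\lambda\geq0$ is unitary if and only
if one of the following holds:

{\rm(i)} $N\geq3$ is an integer and\/ $q\geq0$;

{\rm(ii)} $N\geq3$ is an integer and\/ $q=-1/\big((N+k)(N+k+1)\big)$ for a
positive integer\/ $k$;

{\rm(iii)} $\lambda=0$ and\/ $c$ is a positive even integer.}

\medskip

\noindent
{\bf Corollary 1.} {\it For every\/ $N\geq3$, the simple\/ $\WW_N$ algebra
with central charge\/ $c>0$ is unitary if and only if\/ $c\geq N-1$ or
\[
c=(N-1)\Big(1-\frac{N(N+1)}{(N+k)(N+k+1)}\Big),\qquad k=1,2,\ldots\,.
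\]}

Theorem 1 will be proved in Subsect.\ \ref{specsect}--\ref{stripsect}.

\subsection{The cubic Hamiltonian and its spectrum}
\label{specsect}

Let $h=(h_1,h_2,h_3)$ satisfy $h_1+h_2+h_3=0$ and $h_1h_2\neq0$, and let
$\rho\neq0$. We put
\bea \label{param}
\sigma=h_1h_2h_3,\qquad N=-\rho h_1h_2,\qquad q=\frac{h_3^2}{h_1h_2},
\qquad u=-\sigma\rho=Nh_3 .
\eea
Then (\ref{Nq}) becomes
\bea \label{sym}
c+1=-\rho(h_1h_2+h_1h_3+h_2h_3)-\rho u^2,\qquad
1/\lambda=3\rho u^2+4(c-1),
\eea
which is symmetric in the $h_i$. Let $\VV=\bigoplus_n\VV_n$ be the tensor
product of $\WW(c,\lambda)$ with the algebra of a current $J$ of level
$\rho$, that is, $[J_m,J_n]=\rho m\delta_{m,-n}$. We extend the bilinear
form by making $J_m$ the transpose of $J_{-m}$, and write $H$ for the
weight operator. The substitution
$(h,\rho)\mapsto(\alpha h,\alpha^{-2}\rho)$ only rescales $J$. With normal
ordering understood, define
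\bea \label{V}
U=(8\rho\lambda)^{-1/2}\,W,\qquad
V=\frac{J^3}{6\rho^2}+\frac{JL}{\rho}+U,
\eea
and
\bea \label{D}
D=V_0+\frac\sigma2\sum_{m>0}mJ_{-m}J_m+\frac u2H,\quad
e_k=(\ad D)^kJ_{-1},\quad f_k=(-\ad D)^kJ_1 .
\eea
To a polynomial $g(x_1,\ldots,x_n)$ we assign a vector $\ket g\in\VV_n$ by
linear extension of
$x_1^{k_1}\cdots x_n^{k_n}\mapsto e_{k_n}\cdots e_{k_1}\vac$. The bilinear
form evaluated on $\ket g$ and $\ket{g'}$ is denoted by $B_u(g,g')$.

A {\em plane partition} $\pi$ is a finite set of boxes
$\Box=(i,j,l)\in\ZZ_{\geq0}^3$, closed under decreasing the coordinates.
If it contains $(i,j,l)$, it has at least $(i+1)(j+1)(l+1)$ boxes. The
number of plane partitions with $n$ boxes is $\dim\VV_n$, since both have
the generating function $\prod_m(1-z^m)^{-m}$. The {\em content} of a box is
\[
h(\Box)=ih_1+jh_2+lh_3 .
\]
For a symmetric polynomial $s$ in $\vert\pi\vert$ variables, $s(\pi)$ is
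its value on the contents of $\pi$.

We shall use the following known results.

\smallskip

(A) {\em Free fields} \cite{SV13,MO19,Pr16,L21}. Let $N$ be a positive
integer, and take $N$ commuting currents $J^i$ of level
$\rho_i=-1/(h_1h_2)$. Let $H^i$ be their weight operators,
$V^i=(J^i)^3/(6\rho_i^2)$ and $u_i=-\sigma\rho_i$. Set $J=\sum J^i$,
$\rho=\sum\rho_i$, and
\bea \label{coprod}
V_0=\sum_iV^i_0+\frac12\sum_{i<j}\Big(\sigma\sum_{m\in\ZZ}mJ^i_{-m}J^j_m
+u_jH^i-u_iH^j\Big),
\eea
\bea \label{LU}
L=\frac12V_0\,\partial J-\frac{J^2}{2\rho},\qquad
U=\frac16\Big(V_0-\Big(\frac{J^3}{6\rho^2}+\frac{JL}\rho\Big)_0\Big)
\partial L .
\eea
Then $J,L,U$ generate the Miura image of the principal $W$-algebra of
$\gl_N$ (see also \cite{ALY19}), and $V_0$ is the zero mode of the field
$V$ in (\ref{V}). This algebra is freely generated by fields of weights
$1,\ldots,N$. For $N\geq3$ and finite $\lambda$ it is a quotient of $\VV$,
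and hence agrees with $\VV$ up to weight $N$. One has $U=0$ for $N\leq2$,
and $L=0$ for $N=1$.

\smallskip

(B) {\em Yangian relations} \cite{SV13,MO19,T17}. In these realizations the
$e_k$ and $f_k$ generate an action of the affine Yangian of $\gl_1$, and
$\vac$ has the highest weight $1+\sigma\rho/z$. The defining relations
reduce every word in $e_k,f_k,D,H$ applied to $\vac$ to a combination of
vectors $\ket g$. The coefficients are polynomials in $\rho$ and $h$,
symmetric in $h$.

\smallskip

(C) {\em The MacMahon module} (\cite{FJMM12}; in Yangian form,
\cite{Pr16}). Call $h$ {\em generic} if $h_1/h_2$ is not rational. For
generic $h$ and every $u$, the Yangian has a module whose basis is the set
of plane partitions, the empty one having the highest weight $1-u/z$. The
operator $e_k$ adds a box and $f_k$ removes one. Their matrix elements are
$h(\Box)^k$ and $h(\Box)^k(u-h(\Box))$, respectively, times factors
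independent of $k$ and $u$.

\smallskip

(D) {\em Jack polynomials} \cite{SV13,T17}. For $N=1$ and real $h$ with
$h_1h_2<0$, the Fock space has the orthogonal basis of Jack polynomials,
labeled by the Young diagrams in the plane $l=0$. In this basis $e_k$ adds
a box, with a matrix element $h(\Box)^k$ times that of $J_{-1}$. For
$h=(1,-1,0)$ they are the orthonormal Schur polynomials, and the nonzero
matrix elements of $J_{-1}$ are equal to one.

\smallskip

We now interpolate in $N$. With $T=L+J^2/(2\rho)$, one has
\[
e_1=T_{-1},\quad f_1=T_1,\quad [T_{\pm1},J_m]=-mJ_{m\pm1},
\]
\[
[V_0,J_m]=-mT_m,\quad [L_m,U_0]=2mU_m .
\]
On vectors of bounded weight, these formulas successively express $J_m$,
$V_0$, $L_m$, $U_0$ and $U_m$ through $J_{\pm1}$, $D$ and $H$. By (B),
every word in the modes of $J,L,U$ applied to $\vac$ is thus a combination
of vectors $\ket g$, with coefficients in $\CC[h,\rho^{\pm1}]$ that are
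symmetric in $h$. In a fixed basis of $\VV$, each such identity is an
identity between rational functions of $h$ and $\rho$. It holds for all
large integers $N$, and therefore for all $N$.

It follows that the vectors $\ket g$ span $\VV$. It also follows that the
vacuum expectation values of $J,L,U$ are given by {\em universal} elements
of $\CC[h,\rho^{\pm1}]$, symmetric in $h$. These make sense also where
$\lambda$ is infinite. At $u=mh_i\neq0$, with $m$ a positive integer, they
are realized by $m$ currents as in (A), after a permutation of the indices.

For generic $h$, (C) gives
\bea \label{gram}
B_u(g,g')=\sum_{\vert\pi\vert=n}t_u(\pi)\,\ell'_\pi(g)\,\ell_\pi(g'),
\qquad t_u:=\prod_{r=1}^n(u-x_r).
\eea
Here the linear forms $\ell_\pi,\ell'_\pi$ do not depend on $u$, and they
are multiplied by $s(\pi)$ when their argument is multiplied by a symmetric
polynomial $s$. Consequently
\bea \label{exchange}
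B_u(sg,g')=B_u(g,sg'),\qquad B_u(g,t_vg')=B_v(g,t_ug'),
\eea
and $\prod_\pi(s-s(\pi))$ acts as zero modulo the radical of $B_u$. By
continuity, these three statements hold for every $h$ with $\sigma\neq0$.

We can now give the nonlinear version of (\ref{falling}).

\medskip

\noindent
{\bf Lemma 1.} {\it Let\/ $h$ be real with\/ $\sigma\neq0$, and let\/
$\{\alpha,\beta,\gamma\}=\{1,2,3\}$ with\/ $h_\alpha h_\beta<0$. Let\/ $R$
be a Young diagram in the\/ $(\alpha,\beta)$ plane, none of whose contents
equals\/ $h_\gamma$. Then no other plane partition has the same multiset of
contents. Moreover, there are a real polynomial\/ $g_R$ and a constant\/
$C>0$ such that, for all\/ $u$,
\bea \label{product}
B_u(g_R,g_R)=C\prod_{\Box\in R}\frac{u-h(\Box)}{h_\gamma-h(\Box)}\,,
\eea
and\/ $sg_R=s(R)g_R$ modulo the radical of\/ $B_u$ for all symmetric\/ $s$.}

\medskip

Indeed, a plane partition that leaves the plane has a box of content
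$h_\gamma$. Within the plane, the contents determine
\[
1-(1-z^{h_\alpha})(1-z^{h_\beta})\sum_{\Box\in R}z^{h(\Box)} .
\]
This is the alternating sum of $z^{ih_\alpha+jh_\beta}$ over the corners
$(i,j)$ of the boundary of $R$. As $h_\alpha h_\beta<0$, the exponents are
strictly monotone along the boundary, so they determine $R$.

Hence there is a real symmetric polynomial $P$, depending continuously on
$h$ near the given value, that equals $1$ on $R$ and $0$ on the other plane
partitions of the same size. By (\ref{gram}) and continuity, $(s-s(R))Pg$
lies in the radical of $B_u$ for every $g$. At $u=h_\gamma$ we have a
single current of positive level $-1/(h_\alpha h_\beta)$. Choose a real $g$
for which $\ket g$ is the Jack polynomial of $R$ there, and put $g_R=Pg$.
By (D), $\ket{g_R}=\ket g$ at this value of $u$, so that
$C=B_{h_\gamma}(g_R,g_R)>0$. The second identity in (\ref{exchange}), with
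$v=h_\gamma$, gives (\ref{product}). This proves Lemma 1.

\subsection{Unitarity bounds from factorized norms}
\label{boundsect}

Let $\lambda>0$, so that $N>2$. If $h$ is real and $\rho>0$, then $\ket g$
is a real vector for every real $g$, and the Fock space of $J$ is positive.
Unitarity therefore requires $B_u(g,g)\geq0$.

For $q=0$ we take $h=(1,-1,0)$ and $\rho=N$. When $N$ is an integer,
(\ref{coprod}) shows that $e_k$ is the sum of the corresponding operators
of the $N$ factors. By (D), $e_0-e_2$ creates one box in an empty factor
and annihilates a factor that has one box. Thus the norm square of
$(e_0-e_2)^n\vac$ is
\bea \label{qzero}
n!\,N(N-1)\cdots(N-n+1).
\eea
Since it is a polynomial in $N$, this formula holds for all $N$. If
$m<N<m+1$ for an integer $m$, it gives a vector of negative norm and of
weight $m+2$.

For $q<0$, the condition $c>0$ allows us to write $q=-1/(p(p+1))$ with
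$p=N+k$ and $k>0$ real. We take
\[
h=(p,-p-1,1),\qquad u=N,\qquad \rho=\frac N{p(p+1)}>0 .
\]
Suppose that $k$ is not an integer, and let $\kappa=\lceil k\rceil$.
Consider the rectangle $0\leq i\leq\kappa+1$, $0\leq j\leq\kappa$, $l=0$,
whose contents are $(i-j)p-j$. They are nonpositive for $i\leq j$. For
$i>j$ they exceed $N$, except for the content $p-\kappa$ of the last box,
which lies in $(N-1,N)\subset(1,N)$. Hence Lemma 1 applies with
$h_\gamma=1$, and exactly one factor in (\ref{product}) is negative.
Unitarity thus forces $k$ to be a positive integer.

Suppose next that $m<N<m+1$ for an integer $m$. Since now
$p\geq N+1>m+1$, Lemma 1 applies to the row $i=j=0$, $0\leq l\leq m+1$ in
the $(2,3)$ plane, with $h_\gamma=p$. It gives the norm square
\bea \label{row}
C\,\frac{N(N-1)\cdots(N-m-1)}{p(p-1)\cdots(p-m-1)}<0 .
\eea
This establishes the necessity of (i) or (ii) when $q\leq0$.

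For $\lambda=0$ we repeat the argument of \cite{BNRT07}. Take $M$ complex
currents with
$[a^\mu_m,\bar a^\nu_n]=m\delta_{\mu\nu}\delta_{m,-n}$. The bilinears
$\sum_\mu\partial^ia^\mu\,\partial^j\bar a^\mu$ close under commutators up
to a central term proportional to $M$ \cite{PRS90,BK90}. For arbitrary $M$,
the vacuum module of this Lie algebra is $\WW(2M,0)$ (see
Appendix~\ref{AA}). The modes of the bilinears are the sums
$\sum_{r,\mu}P(r)\,a^\mu_{-r}\bar a^\mu_{r-m}$ with arbitrary polynomials
$P$. On vectors of bounded weight only finitely many $r$ contribute. Hence
there are modes $X_{rs}$, independent of $M$, which act there as
$\sum_\mu a^\mu_{-r}\bar a^\mu_{-s}$.

Fix an ordering of the factors in $\det(X_{rs})_{r,s=1}^n\vac$. The norm
square of this vector is a polynomial in $M$ of degree at most $n$. It
vanishes for $M=0,\ldots,n-1$, when the matrix has rank less than $n$, and
it is positive for $M=n$. It is therefore a positive multiple of
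$M(M-1)\cdots(M-n+1)$. Thus $c=2M$ must be an even integer, in agreement
with \cite{KL00}.

\subsection{Fock space realizations}
\label{focksect}

The stress-energy tensor in (\ref{LU}) differs from the standard one of the
Fock space. The next lemma shows that this does not matter. It is an
algebraic form of an idea used for the Virasoro algebra in \cite{BS90} and
for $\WW_3$ in \cite{CTW23}.

\medskip

\noindent
{\bf Lemma 2.} {\it Let\/ $X$ be a unitary vertex operator algebra with\/
$X_0=\CC\vac$. Suppose that\/ $L'\in X_2$ and\/ $W'\in X_3$ satisfy\/
$\theta L'=L'$ and\/ $\theta W'=-W'$, and have the same vacuum expectation
values as\/ $L$ and\/ $W$ in\/ $\WW(c,\lambda)$. Then\/ $(c,\lambda)$ is
unitary. If\/ $L'$ and\/ $W'$ generate a quotient of\/ $\WW(c,\lambda)$,
the form on this quotient is nondegenerate.}

\medskip

For $b$ of weight $n>0$, define $\gamma(b)$ by
$(\theta b)_{(2n-1)}b=(-1)^n\gamma(b)\vac$. This definition does not
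involve the conformal vector. Write $b=\sum_{k<n}\partial^kb^{(k)}$ with
$b^{(k)}$ quasiprimary. Differentiating the two-point functions of the
$b^{(k)}$, we obtain
\bea \label{gamma}
\gamma(b)=\sum_{k<n}\frac{(2n-1)!}{(2n-2k-1)!}\;\Vert b^{(k)}\Vert^2 .
\eea
So $\gamma$ is positive definite on $X_n$.

Now let $b\in\WW(c,\lambda)$ be quasiprimary, so that its norm square is
$\gamma(b)$. Express $b$ by words in the modes of $L,W$, and let $b'\in X$
be the same expression in $L',W'$. By the Borcherds identity, $\gamma(b)$
is a fixed combination of vacuum expectation values of the generators.
Hence $\gamma(b)=\gamma(b')\geq0$, with equality only if $b'=0$. Finally,
$\WW(c,\lambda)$ has no vectors of weight one. It is thus the orthogonal
sum of the spaces of $k$-th derivatives of quasiprimary vectors, and
differentiation multiplies norms by positive numbers. This proves Lemma 2.

\medskip
{\bf Remark 1:} Nothing is gained by passing to other representations.
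Suppose that $\WW(c,\lambda)$ has a unitary positive-energy module, with a
normalized ground state $\psi$. For $b$ quasiprimary of weight $n$, the
commutator formula shows that $\Vert b_{-m}\psi\Vert^2$ is a polynomial in
$m>0$ of degree at most $2n-1$. The coefficient of $m^{2n-1}$ is
$\gamma(b)/(2n-1)!$. Hence $\gamma(b)\geq0$, and $(c,\lambda)$ is unitary.
\smallskip

In case (i) we use (A) with $h_1h_2=-1$ and $h_3=\sqrt{-q}$. All currents
have level one, and $\theta J^i=-J^i$. Since $\sigma$ and $u_i$ are purely
imaginary, (\ref{coprod}) gives $\theta V_0\theta=-V_0$. Then (\ref{LU})
gives $\theta L=L$ and $\theta U=-U$. As $\rho\lambda>0$, the field $W$ is
a real multiple of $U$, and Lemma 2 applies.

In case (ii) the simple quotient is the coset of
$\mathfrak{su}(N)_{k+1}$ in
$\mathfrak{su}(N)_k\otimes\mathfrak{su}(N)_1$, and is therefore unitary
\cite{ACL19}. In case (iii), Lemma 2 applies to the bilinears in $M=c/2$
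complex currents. All points listed in Theorem 1 are thus unitary.

\subsection{The region $q>0$}
\label{stripsect}

For $q>0$ we normalize $h_3=1$, so that $h_1+h_2=-1$ and $h_1h_2=1/q$. If
$q\geq4$, then $h_1,h_2<0$, and the content of $(i,j,l)$ is at most $l$. If
$q<4$, then $h_2=\bar h_1$ is not real, and the only real contents are the
integers $l-i$ with $i=j$.

\medskip

\noindent
{\bf Lemma 3.} {\it Let\/ $q>0$, and fix an integer\/ $v>\max(n,2)$. The
quotient\/ $E_n$ of\/ $\CC[x_1,\ldots,x_n]$ by the radical of\/ $B_v$ has
dimension\/ $\dim\VV_n$ and depends continuously on\/ $h$. The symmetric
polynomials act on it with the joint eigenvalues\/ $s(\pi)$,
$\vert\pi\vert=n$, counted with multiplicity. Every\/ $B_u$ descends to\/
$E_n$, where
\bea \label{factor}
B_u(\,\cdot\,,\,\cdot\,)=B_v(\,\cdot\,,\,t_ut_v^{-1}\,\cdot\,).
\eea
In particular, the rank of\/ $B_u$ is at least the number of\/ $\pi$ with\/
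$t_u(\pi)\neq0$.}

\medskip

At $N=v$, the space $\VV_n$ is the weight $n$ subspace of the Miura image.
Its form is nondegenerate by Subsect.\ \ref{focksect}. Hence $B_v$ has the
constant rank $\dim\VV_n$, which gives the first assertion. For generic
$h$, (\ref{gram}) then shows that the $\ell_\pi$ form a basis of the dual
of $E_n$. This gives the eigenvalues for generic $h$, and for all $h$ by
continuity. No content that occurs is equal to $v$, so $t_v$ is invertible
modulo the radical of any $B_u$. The remaining assertions now follow from
(\ref{exchange}). This proves Lemma 3.

Let $m<N<m+1$ with an integer $m\geq2$. A box of content $u=N$ must have
$l\geq m+1$ and $(i,j)\neq(0,0)$. It does not occur in a plane partition
with $m+2$ boxes. By Lemma 3, the form of $\WW(c,\lambda)$ is nondegenerate
up to weight $m+2$ for all $q>0$, so its signature in these weights does
not depend on $q$. By (\ref{qzero}) there is a vector of negative norm in
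these weights at $q=0$, hence for small $q>0$, hence for all $q>0$.

This proves Theorem 1.

\section{Classification: the case $\lambda<0$}
\label{sec3}

We now have $N=1+x$ with $0<x<1$.

\medskip

\noindent
{\bf Theorem 2.} {\it A point with\/ $\lambda<0$ is unitary if and only if
one of the following holds:

{\rm(i)} $q=1/\big(x(1-x)\big)$;

{\rm(ii)} there are integers\/ $M,M'\geq2$ such that
\bea \label{series}
x=\frac M{M+M'}\,,\qquad q=\frac{(M+M')^2}{M+M'-1}\,.
\eea}

Case (i) is the parafermion curve, on which $c=(2+4x)/(1-x)$ takes every
value greater than $2$.

\subsection{Constraints in low weights}

Let first $q\leq0$, so that $c<1$. The component of $W^4$ orthogonal to the
Virasoro descendants of the vacuum is primary. Its norm square is
\bea \label{W4}
\frac{16}3\,c\,(c+2)\Big(\frac8{5c+22}-\lambda\Big)>0
\eea
(see Appendix~\ref{AA}). By \cite{FQS86}, a unitary Virasoro module with
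$0<c<1$ has $c=1-6/(m(m+1))$ and lowest weight $(y^2-1)/(4m(m+1))$, for
some integers $m\geq3$ and $y$. Lowest weight four would require
$(4m+2)^2-y^2=3$, which is impossible. So no point with $q\leq0$ is
unitary.

Next let $q>0$ and $h_3=1$. A box of content $u=1+x$ has $l\geq2$ and
$(i,j)\neq(0,0)$. In a plane partition with six boxes it can only be
$(1,0,2)$ or $(0,1,2)$, and in both cases $x(1-x)=h_1h_2=1/q$. By Lemma 3,
the form is nondegenerate up to weight six throughout the connected region
\[
0<x<1,\qquad 0<q<\frac1{x(1-x)} .
\]
This region contains points with $c<\frac12$. At these points the Virasoro
vacuum module has a vector of negative norm in weight six, because its Gram
determinant there is a positive multiple of $c^4(2c-1)(5c+22)^2(7c+68)$.
Hence the whole region is nonunitary.

\subsection{Unitarity bounds from changes of signature}

It remains to consider $q>1/(x(1-x))$. We write $q=1/(a(1-a))$ with
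$a<x<1-a$, and take
\bea \label{hneg}
h=(-a,\,a-1,\,1),\qquad u=1+x,\qquad \rho=-Nq<0 .
\eea
Since $\rho\lambda>0$, real polynomials again give real vectors. But the
Fock space of $J$ is now indefinite, so a negative value of (\ref{product})
does not by itself contradict unitarity. We introduce the coordinates
\[
\xi=\frac xa>1,\qquad \eta=\frac{1-x}a>1,\qquad a=\frac1{\xi+\eta}\,.
\]
A box $(i,j,l)$ has the content $d+(j-i)a$, where $d:=l-j$. This equals $u$
precisely when
\bea \label{pit}
i-j=(d-2)\,\xi+(d-1)\,\eta .
\eea

\noindent
{\bf Lemma 4.} {\it Consider a segment in the quadrant\/ $\xi,\eta>1$ on
which\/ $a$ is not constant. Let\/ $O$ be an interior point, and let\/ $R$
be a Young diagram with\/ $n$ boxes that satisfies the hypotheses of Lemma 1
at\/ $O$. Assume that

{\rm(a)} for each\/ $\pi\neq R$ with at most\/ $n$ boxes,
$t_u(\pi)$ vanishes everywhere or nowhere on the segment;

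{\rm(b)} $t_u(R)$ vanishes only at\/ $O$, and the product in\/
\eqref{product} changes sign there.

\noindent
Then there is no unitary point on that side of\/ $O$ on which the product
becomes negative.}

\medskip

At points with irrational $a$, the rank of $B_u$ is at most the number of
$\pi$ with $t_u(\pi)\neq0$, by (\ref{gram}). These points are dense, so by
(a) and (b) the same bound holds at all points other than $O$. Lemma 3
gives the opposite inequality. Thus the rank on $E_n$, and with it the
signature, is constant on each side of $O$. For the same reason the
signature on $E_r$, $r<n$, is constant on the whole segment.

Near $O$, the joint eigenvalue belonging to $R$ is simple by Lemma 1. Its
eigenline splits off continuously from $E_n$, and orthogonally by
(\ref{exchange}). On the complement, the argument just given shows that the
signature is constant across $O$. On the eigenline, the sign is that of
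(\ref{product}). Hence $\VV_n$ has exactly one more negative square on the
side in question than on the other side.

Now $\VV_r$ is the orthogonal sum of the weight $r$ subspace of
$\WW(c,\lambda)$ and of its subspaces of lower weight tensored with Fock
subspaces of constant signature. By induction on $r$, the signature of
$\WW(c,\lambda)$ is constant in the weights $r<n$. The additional negative
square therefore belongs to the weight $n$ subspace of $\WW(c,\lambda)$.
This proves Lemma 4.

\medskip

Suppose that $\eta$ is not an integer, and let $M'=\lceil\eta\rceil\geq2$.
Keeping $\xi$ fixed, we increase $\eta$ slightly beyond the point $O$ where
$\eta=M'$. We take
\[
R=\{(i,0,l):\ 0\leq i\leq M',\ 0\leq l\leq2\},\qquad n=3(M'+1).
\]
The solutions of (\ref{pit}) on this segment are as follows.
\begin{itemize}
\item For $d=1$ the equation does not involve $\eta$.
\item For $d=2$ it holds only at $O$, for the boxes $(M'+j,j,j+2)$. The
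only plane partition with at most $n$ boxes that contains one of them is $R$.
\item For $d\geq3$ we have $l\geq3$ and $i\geq\xi+2\eta>M'$, which requires
more than $n$ boxes.
\item For $d\leq0$ we have $j\geq l\geq2\xi+\eta>M'+1$, which again
requires more than $n$ boxes.
\end{itemize}
Near $O$ we have $(M'+1)a<1$, so all contents $l-ia$ of $R$ exceed
$h_2=a-1$. Lemma 1 applies with $\gamma=2$, and a factor of (\ref{product})
is negative exactly when $h(\Box)<u=2-\eta a$. This happens for the
$2(M'+1)$ boxes with $l\leq1$, and for the boxes with $l=2$ and $i>\eta$.
The product is thus negative just below $\eta=M'$ and positive just above.
By Lemma 4 the initial point is not unitary.

Hence $\eta=M'\geq2$ must be an integer. Suppose that $\xi$ is not an
integer, and let $M=\lceil\xi\rceil\geq2$. Keeping $\eta$ fixed, we
increase $\xi$ slightly beyond the point $O$ where $\xi=M$. This time we take
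\[
R=\{(0,j,l):\ 0\leq j\leq M,\ 0\leq l\leq M+1\},\qquad n=(M+1)(M+2).
\]
We go through the solutions of (\ref{pit}) again.
\begin{itemize}
\item For $d\geq2$ we have $i\geq M'$ and $l\geq2$. A plane partition
containing such a box also contains $(M',0,2)$, whose content is $u$ on the
whole segment.
\item For $d=1$ the equation holds only at $O$, for the boxes
$(i,M+i,M+i+1)$. The only plane partition with at most $n$ boxes that
contains one of them is $R$.
\item For $d\leq0$ we have $j\geq l\geq2\xi+\eta>2M$, which requires more
than $n$ boxes.
\end{itemize}
Near $O$ we have $(M+1)a<1$. The contents $d+ja$ of $R$ therefore lie below
$h_1=-a$ if $d<0$, and above it otherwise. Lemma 1 applies with $\gamma=1$,
and a factor of (\ref{product}) is negative exactly when
$-a<h(\Box)<u=1+\xi a$. This happens for the $M+1$ boxes with $d=0$, and
for the boxes with $d=1$ and $j<\xi$. There are $M$ of the latter just
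below $\xi=M$, and $M+1$ just above. Lemma 4 again excludes the initial
point.

Thus $\xi=M$ and $\eta=M'$ are both integers, which is (\ref{series}). The
conditions of Theorem 2 are therefore necessary.

\subsection{Realization of the unitary points}

We treat both cases together. In case (i) put $M'=1$ and $a=1-x$, and in
case (ii) put $a=1/(M+M')$. Then $N=2-M'a$, and we again use (\ref{hneg}).

Consider a tensor product of three factors. The first and the third are
single currents $J^1$ and $J^3$ of level $\rho_1=\rho_3=-1/(h_1h_2)$. The
second has generators $J^2,L^2,U^2$ (superscripts label the factors), with
the universal expectation values for $h$ and some level $\rho_2$. Its field
$V^2$ is formed as in (\ref{V}). We define $J,L,U$ in the product by
(\ref{coprod}) and (\ref{LU}).

If $-\rho_2h_1h_2$ is a positive integer, this is the realization (A), with
all currents except the outer two grouped together. In that case $J,L,U$
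have the universal expectation values for $\rho=2\rho_1+\rho_2$. Moreover,
for $m\geq0$ the vectors $J_mL$ and $J_mU$ are orthogonal to the whole
tensor product. Both statements are identities between polynomials in
$\rho_2^{\pm1}$ and $\rho^{-1}$. They therefore hold whenever $\rho_2$ and
$\rho$ are nonzero.

We now choose
\[
\rho_2=-\frac{M'}{h_2h_3}>0,\qquad\hbox{so that}\qquad
u_2=M'h_1,\qquad u=2-M'a=N .
\]
By the symmetry in $h$, we may take for the second factor the current $J^2$
tensored with the simple $\WW_{M'}$ algebra $Y$ whose parameter is
$q_2=h_1^2/(h_2h_3)$. In case (i), $Y=\CC$. In case (ii),
\[
q_2=-\frac1{(M'+k)(M'+k+1)}\qquad\hbox{with}\quad k=M-1\geq1 .
\]
Hence $Y$ is unitary, by \cite{GKO86} for $M'=2$ and by Theorem 1 for
$M'\geq3$. Its conjugation fixes $L^2$ and changes the sign of $U^2$,
because $U^2$ is zero for $M'\leq2$ and a real multiple of the normalized
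primary field otherwise. The form on the product is nondegenerate, so $L$
and $U$ commute with $J$.

We extend the conjugation $\theta$ of $Y$ to the product by
\bea \label{theta}
\theta J^1=-J^3,\qquad \theta J^2=-J^2,\qquad \theta J^3=-J^1 .
\eea
The first sum in (\ref{coprod}) changes sign under $\theta$. So does the
second: its terms have real coefficients and are antisymmetric in $i$ and
$j$, and $\theta$ reverses the order of the factors. Thus
$\theta V_0\theta=-V_0$, and (\ref{LU}) gives $\theta L=L$ and
$\theta U=-U$. Since $\rho\lambda>0$, also $\theta W=-W$.

The currents $K$ with $\theta K=-K$ form a real space with the orthogonal
basis
\[
J^1+J^3,\qquad \sqrt{-1}\,(J^1-J^3),\qquad J^2 .
\]
Their levels are $2\rho_1<0$, $-2\rho_1>0$ and $\rho_2>0$. There is thus
just one negative direction. The total current $J$ belongs to this space
and has level $\rho<0$, so its orthogonal complement is positive definite.
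The commutant $X$ of $J$ is the tensor product of $Y$ with the algebra of
the two currents in this complement, and is therefore unitary. It contains
$L$ and $W$, and Lemma 2 applies.

This proves Theorem 2.

\section{Concluding remarks}

The algebras $\WW(c,\lambda)$ exist for all values of the two parameters,
but unitarity leaves only countably many curves and points. In the
language of higher spin gravity, a unitary theory with $\WW_\infty[N]$
symmetry and real $N>2$ has integer $N$, whatever its central charge. As
for bilocal fields \cite{BNRT07}, positivity turns a continuous structure
constant into a number of free fields.

The half-plane $\lambda<0$ behaves differently. Each of its unitary points
arises by placing a discrete series algebra, or a single current, between
two currents that are conjugate to each other. We have not seen the series
(\ref{series}) identified as unitary before, apart from the case $M'=2$.
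There the central charge is $6M-3M/(M+2)$, which is that of the commutant
of $\mathfrak{su}(2)_M$ in the small $\mathcal N=4$ superconformal algebra.
Products of Miura factors attached to different $h_i$ are known from
\cite{PR19}. What we add to them is the real structure (\ref{theta}). For
fixed $M$ and $M'\to\infty$ the series tends to the point $c=2M$,
$\lambda=0$. The discrete series with $k=M$ and $N\to\infty$ approaches the
same point from the other side.

We have classified the algebras that admit unitary positive-energy
representations, but not these representations themselves. That problem,
and the analogous one for the even spin family, are not addressed here.

\appendix
\section{Computations in low weights}\label{AA}

The normalizations in (\ref{sym})--(\ref{D}) can be checked against the
spectrum of $D$, whose eigenvalue on $\pi$ is the sum of the contents. In
weight two, with $\vac$ omitted,
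\[
DJ_{-1}^2=J_{-2},\qquad
DJ_{-2}=\frac1\rho J_{-1}^2+2L_{-2}-uJ_{-2},\qquad
DL_{-2}=\frac c{2\rho}J_{-2}+uL_{-2}.
\]
The characteristic polynomial is $z^3-\big(u^2+(c+1)/\rho\big)z+u/\rho$. It
equals $\prod_i(z-h_i)$ by (\ref{param}) and (\ref{sym}). In weight three,
with $U=wW$, one finds
\[
\mathrm{tr}\,D^2=\frac{31}2u^2+\frac{14c+26}\rho+12w^2 .
\]
The six plane partitions give
$10\sum_ih_i^2=20u^2+20(c+1)/\rho$. The two expressions agree precisely
when $w^2=1/(8\rho\lambda)$.

For (\ref{W4}), note that $W^4=W_{-1}W$ has the norm square
$\frac c3\big(31-16(c+2)\lambda\big)$ by (\ref{lambda}), and is orthogonal
to $\partial W$. Its scalar products with $L_{-4}\vac$ and $L_{-2}^2\vac$
are $3c$ and $5c$. The Gram matrix of these two vectors has the diagonal
entries $5c$ and $c(c+8)/2$, and the off-diagonal entry $3c$. The
projection of $W^4$ onto their span thus has the norm square
$c(9c+142)/(5c+22)$. Subtracting it gives (\ref{W4}).

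Finally, represent the bilinear
$\sum_\mu\partial^ia^\mu\,\partial^j\bar a^\mu$ by the monomial $x^iy^j$.
Then $L=1$ and $W=(x-y)/\sqrt6$. By Wick's theorem, up to a central term,
\[
\sum_r\frac{z^r}{r!}\,W_{(r)}F=\frac1{\sqrt6}
\Big((z+x)(z+2x)F(x+z,y)-(z+y)(z+2y)F(x,y+z)\Big).
\]
Modulo total derivatives, i.e., at $y=-x$, the operator $W_{(1)}$
multiplies a homogeneous $F$ by $(6+2\deg F)\,x/\sqrt6$. Hence
$L,W,W^4,\ldots$ and their derivatives form a basis of the bilinears. The
vacuum module of this Lie algebra is freely generated by them, so it is one
of the algebras $\WW(2M,\lambda)$. The same formula gives
$W^4=(5x^2-6xy+5y^2)/6$ and $W_{(3)}W^4=31\,W$. By (\ref{lambda}),
$\lambda=0$.

\end{document}
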